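\documentclass[reqno]{amsproc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Rc}{\check R}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Emptiness formation probability of the $SU(N)$ Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability $F_n$ that $n$ consecutive sites of the
antiferromagnetic $SU(N)$ Heisenberg chain have the same prescribed colour.
For every $N$ and every translation invariant ground state we prove that
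$\log F_n=-n^2\log C_N+O(n^{3/2}\log^2n)$, where
$C_N=\Gamma(\frac1{2N})/\big(\sqrt\pi\,\Gamma(\frac12+\frac1{2N})\big)$.
For $N\geq3$ the value of the rate appears to be new even as a prediction.
The proof compares $F_n$ with the Boltzmann weight of a gas of charges and
does not use the Bethe ansatz. It rests on a lattice form of the
Bisognano--Wichmann theorem, which we also prove: on a half-line, the ground
state is thermal for the boost operator, at inverse temperature $N$.
\end{abstract}

\maketitle

\section{Introduction}

In a two-dimensional lattice model with a conservation law, or in the ground
state of the associated spin chain, a frozen region of linear size $n$
typically has probability $\exp(-cn^2)$. This is the emptiness formation
probability \cite{KIEU}, and $c$ is the free energy cost of cutting the region
out of the system. For the spin-$\frac12$ Heisenberg chain, $c$ was obtained by
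a saddle-point treatment of a multiple integral \cite{KMST}, see also
\cite{KLNS}, and Gaussian bounds with non-matching constants were proved in
\cite{CNS}. For chains with a symmetry of higher rank the problem has remained
open. There the exact results on correlations of the isotropic chain concern
two or three sites \cite{BHN,RK}, and we know of no prediction for $c$.

In this paper we solve the problem for the $SU(N)$ chain. Our use of a limiting case has a precedent in
the work of Colomo and Pronko on the free-fermion six-vertex model in an
L-shaped domain \cite{CP}. They treat the emptiness formation probability as a
Coulomb gas, and fix its free energy by following a parameter to a limiting
value at which the probability is an explicit product.

No determinant is available in our case. The charges will be the rapidities of
the frozen sites, and the parameter will be an imaginary shift between two
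groups of them. At the limiting value of the shift the probability again
becomes an explicit product. The maximum principle, together with one
derivative at this point, then determines the free energy.

\subsection{The model}

Let $V=\mathbb{C}^N$, $N\geq2$, with basis vectors $|1\rangle,\dots,|N\rangle$
called colours, and let $P$ be the permutation operator on $V\otimes V$. The
Hamiltonian of the chain is \cite{Su}
\begin{equation}
H=\sum_{j\in\mathbb{Z}}P_{j,j+1}.
\end{equation}
By a \emph{ground state} we mean a translation invariant state $\omega$ of the
infinite chain that minimizes $\omega(P_{j,j+1})$. Every limit point of
translation averaged ground states of periodic chains is of this kind.

For multi-indices $a,b\in\{1,\dots,N\}^n$ we write $E_{ab}=|a\rangle\langle b|$.
We set $\one=(1,\dots,1)$ and $\Pi=E_{\one\one}$. The emptiness formation
probability is
\begin{equation}
F_n=\omega(\Pi),\qquad\text{with $\Pi$ acting on the sites $1,\dots,n$}.
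\end{equation}

\subsection{Rapidities and the gas of charges}

The matrix
\begin{equation}
\Rc(x)=\frac{1+\rmi xP}{1+\rmi x}
\end{equation}
solves the Yang--Baxter equation and satisfies $\Rc(0)=1$ and
$\Rc(x)\Rc(-x)=1$. For real $x$ it is unitary, and $\|\Rc'(x)\|=2/(1+x^2)$.

Let $\xi=(\xi_1,\dots,\xi_n)$ be a real tuple. We call its entries \emph{lines},
and their values rapidities. To the exchange of the lines in positions $j,j+1$
we attach the operator $\Rc_{j,j+1}(\xi_j-\xi_{j+1})$ on $V^{\otimes n}$. If
$\xi'$ is a rearrangement of $\xi$, let $U(\xi\to\xi')$ be the product of these
operators along a sequence of exchanges leading from $\xi$ to $\xi'$.

This product depends only on $\xi$ and $\xi'$. Indeed, by the Yang--Baxter
equation and the inversion property it depends only on the permutation. A
permutation that fixes $\xi$ is a product of transpositions of equal entries,
and each of these gives a conjugate of $\Rc(0)=1$.

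We attach to each tuple a copy of $\operatorname{End}V^{\otimes n}$, with
elements $X[\xi]$, and make the identifications
\begin{equation}\label{ident}
(X\otimes1)[\xi,\nu]=X[\xi],\qquad
(UXU^{-1})[\xi']=X[\xi],\quad U=U(\xi\to\xi').
\end{equation}
They define an inductive system of matrix algebras. Let $\mathfrak{L}$ be its
union and $\mathfrak{B}$ the $C^*$-closure of $\mathfrak{L}$. Adding $t$ to all
rapidities gives a group of automorphisms of $\mathfrak{B}$, the \emph{boost}:
\begin{equation}
\sigma_t(X[\xi])=X[\xi+t].
\end{equation}
We identify $X[0,\dots,0]$ with the local operator $X$ on the sites $1,\dots,n$.

\begin{proposition}\label{prop-boost}
Local operators are dense in $\mathfrak{B}$, which is therefore the algebra of
the half-chain $j\geq1$. The group $\sigma$ is strongly continuous. Its
generator $\delta$ is defined on $\mathfrak{L}$, the local operators form a core
for it, and on them
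\begin{equation}\label{K}
\delta(X)=\rmi[K,X],\qquad K=\sum_{j\geq1}j\,P_{j,j+1}.
\end{equation}
\end{proposition}

A ground state thus defines a continuous symmetric function
$F(\xi)=\omega(\Pi[\xi])$, with $F(0,\dots,0)=F_n$. We compare it with the
Boltzmann weight of charges placed at the points $\xi_j$, by setting
\begin{equation}
G(\xi)=\frac{F(\xi)}{\prod_{j<k}\phi(\xi_j-\xi_k)},
\end{equation}
where
\begin{equation}\label{phi}
\phi(x)=\prod_{\pm}
\frac{\Gamma\big(\frac{N\pm\rmi x}{2N}\big)\Gamma\big(\frac{N+1\pm\rmi x}{2N}\big)}
{\Gamma\big(\frac{1\pm\rmi x}{2N}\big)\Gamma\big(\frac{2N\pm\rmi x}{2N}\big)}.
\end{equation}
The function $\phi$ is even, and tends to $1$ as $\Re x\to\pm\infty$, uniformly
in horizontal strips. In the strip $|\Im x|\leq N$ it has simple zeros at
$\pm\rmi$, simple poles at $\pm\rmi N$, and no other zeros or poles. It satisfies
\begin{equation}\label{phiS}
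\phi(x)\phi(x-\rmi N)=S(x),\qquad
S(x):=\frac{(x-\rmi)(x-\rmi N+\rmi)}{x(x-\rmi N)}.
\end{equation}
Euler's product for $\Gamma$ shows that the pair potential is positive definite:
for real $x$,
\begin{equation}\label{kappa}
-\log\phi(x)=\int_0^\infty\kappa(k)\cos kx\,\rmd k,\qquad
\kappa(k)=\frac2k\,\frac{e^{-k}-e^{-Nk}}{1+e^{-Nk}}>0.
\end{equation}

\subsection{Asymptotics: the main result}

Let
\begin{equation}
C_N=\phi(0)^{-1/2}
=\frac{\Gamma\big(\frac1{2N}\big)}{\sqrt\pi\,\Gamma\big(\frac12+\frac1{2N}\big)}.
\end{equation}

\begin{theorem}\label{Th1}
In every ground state, $F_{n+1}\leq C_N^{-2n}F_n$ for all $n\geq1$, and
\begin{equation}\label{main}
\log F_n=-n^2\log C_N+O\big(n^{3/2}\log^2n\big),\qquad n\to\infty.
\end{equation}
The implied constant depends only on $N$.
\end{theorem}

The theorem follows from two bounds on $G$. The first holds for every
configuration of charges. The second is effective when their density varies
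slowly.

\begin{proposition}\label{prop-upper}
For every real $x$ and every real tuple $\nu$ one has $G(x,\nu)\leq G(\nu)$.
\end{proposition}

\begin{proposition}\label{prop-lower}
Let $0<\varepsilon\leq1$, and let $\eta$ be a tuple of $m$ points of
$\varepsilon\mathbb{Z}$ in which no value occurs exactly once. Put
$\hat\eta(k)=\sum_je^{\rmi k\eta_j}$. Then, with $c$ depending only on $N$,
\begin{equation}\label{lower}
\log G(\eta)\geq-\frac{cm}{\varepsilon}
-N\int_0^\infty\kappa(k)\,k\tanh(Nk)\,|\hat\eta(k)|^2\,\rmd k.
\end{equation}
\end{proposition}

Both bounds depend on the following description of ground states, in which
$\psi=\Gamma'/\Gamma$.

\begin{theorem}\label{Th2}
Every ground state has energy per site
\begin{equation}\label{eN}
\omega(P_{j,j+1})=e_N:=-1+\frac2N\Big[\psi\Big(1+\frac1N\Big)-\psi(1)\Big].
\end{equation}
Its restriction to $\mathfrak{B}$ is a KMS state for the boost at inverse
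temperature $N$. That is, for $X,Y\in\mathfrak{B}$ the function
$\omega(X\sigma_z(Y))$ extends from real $z$ to a bounded continuous function on
$0\leq\Im z\leq N$, holomorphic inside, and
\begin{equation}\label{KMS}
\omega\big(X\sigma_{t+\rmi N}(Y)\big)=\omega\big(\sigma_t(Y)X\big),
\qquad t\in\mathbb{R}.
\end{equation}
\end{theorem}

\subsection{Discussion}

For $N=2$ one has $C_2=\Gamma(\frac14)^2/(\pi\sqrt{2\pi})=1.669\ldots$, the
value found in \cite{KMST,KLNS}. Our concern is the range $N\geq3$, where
$C_3\approx2.319$, $C_4\approx2.963$, and $C_N\sim2N/\pi$ for large $N$. We do
not determine the power-law correction to \eqref{main}, which is conjectured for
$N=2$ in \cite{KLNS}. Uniqueness of the ground state is neither used nor proved.

The value \eqref{eN} is the one Sutherland obtained from the nested Bethe ansatz
\cite{Su}. The second statement of Theorem~\ref{Th2} says that the entanglement
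Hamiltonian of the half-chain is exactly $NK$, in analogy with the theorem of
Bisognano and Wichmann \cite{BW}. A linear form is expected from Baxter's corner
transfer matrix \cite{Ba,PKL}, whose relation to boosts goes back to
\cite{Te,Th}. The same picture underlies the vertex operator approach to gapped
chains \cite{JM}, including those of higher rank \cite{Ko}, and the reduced
quantum Knizhnik--Zamolodchikov equation \cite{BJMST}. In those works the
thermal property is a starting hypothesis. Here it is derived from minimality of
the energy, in a chain with no anisotropy.

Several other ideas are borrowed. The function $\varrho$ of Section~\ref{s-strip}
comes from the inversion relation method \cite{St,Ba}, which we use as an
inequality. The trial vector of Appendix~\ref{app-A} is the polynomial of
\cite{DZ,RTVZ}. The passage to the KMS condition uses the theorem of Pusz and
Woronowicz \cite{PW}; a link between bounds in a strip and passivity also appears
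in \cite{GL}.

\section{The ground state}

We first prove an operator inequality for the monodromy matrix and show that
ground states saturate it to leading order. We then construct the boost, and
deduce Theorem~\ref{Th2} by perturbing the inequality.

\subsection{The monodromy matrix in a strip}\label{s-strip}

Define
\begin{equation}
\varrho(x)=N\,\frac{\Gamma(1+u)\Gamma(1+\frac1N-u)}{\Gamma(1-u)\Gamma(\frac1N+u)},
\qquad u=-\frac{\rmi x}N.
\end{equation}
In the strip $0\leq\Im x\leq N/2$ this function is holomorphic, has no zeros, and
is of the order of $1+|x|$. We have $\varrho(0)=1$ and $\varrho'(0)=\rmi e_N$.
The identities $\varrho(x)\varrho(-x)=1+x^2$ and
$\varrho(x)\varrho(\rmi N-x)=x(x-\rmi N)$ give
\begin{equation}\label{rhomod}
|\varrho(x)|^2=1+x^2\quad(\Im x=0),\qquad
|\varrho(x)|=|x|\quad(\Im x=N/2).
\end{equation}

Take $k$ copies of a segment of $n+L$ sites. In each copy, carry the first $n$
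sites through the other $L$, using the operator $(1+\rmi xP)/\varrho(x)$ at each
crossing. Whenever all the $kn$ moving lines have passed the same number of
sites, we may also insert a constant unitary operator acting on these lines.
Call the resulting product $T(x)$, and put $\cH(x)=-\rmi T(x)^{-1}T'(x)$.

\begin{proposition}\label{prop-strip}
For real $x$ the operator $\cH(x)$ is Hermitian and $\cH(x)\geq-c$, where $c$
depends only on $N,k,n$, and not on $L$ or on the insertions.
\end{proposition}

\begin{proof}
Label the tensor factors by lines instead of positions. This multiplies $T$ on
the left by a constant permutation, and the crossing operator becomes
$(P+\rmi x)/\varrho(x)$. The function $T$ is bounded and holomorphic in the
strip, and it is unitary for real $x$.

Let $t$ denote transposition in all the moving lines. It reverses the order in
which the sites and the insertions are met, and replaces $P$ by $P^t$, which is
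$N$ times an orthogonal projector. For $\Im x=N/2$ the two eigenvalues of
$P^t+\rmi x$ have modulus $|x|$. By \eqref{rhomod}, $T^t$ is then unitary. Hence
$\|T\|\leq d^2$ on this line, with $d=N^{kn}$.

The three lines theorem gives $\|T(x+\rmi y)\|\leq d^{4y/N}$ for real $x$. Since
$T(x+\rmi y)=T(x)\big(1-y\cH(x)+O(y^2)\big)$, the claim follows with
$c=\frac4N\log d$.
\end{proof}

\subsection{The ground state energy}

Let $k=n=1$, with no insertions. Then $\cH(0)=\sum_{j=1}^L(P_{j,j+1}-e_N)$, so
every translation invariant state has energy per site at least $e_N$.

To prove the opposite inequality, let $Z(x)$ be the same product as $T(x)$, with
$\varrho(x)$ replaced by $1-\rmi x$. For real $x$,
\begin{equation}
\mathcal{Z}(x):=-\rmi Z(x)^{-1}Z'(x)=\cH(x)+L\chi(x),\qquad
\chi(x)=\frac{\rmd}{\rmd x}\arg\frac{\varrho(x)}{1-\rmi x}.
\end{equation}
Here $\chi(x)=\frac2N\Re\big[\psi(1+\frac1N+u)-\psi(1+u)\big]$. Thus
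$\chi(0)=1+e_N$, and Stirling's formula gives $\chi(x)=O(x^{-2})$ and
$\int_{\mathbb{R}}\chi=2\pi/N$.

The $j$th crossing contributes to $\mathcal{Z}(x)$ the operator
$(1+P_{j,j+1})/(1+x^2)\geq0$, conjugated by the earlier crossings. Only the
preceding crossing fails to commute with this operator, and it equals $1+O(x)$.
Let $\theta_L(x)$ be the lowest eigenvalue of $\mathcal{Z}(x)/L$. We conclude
that, uniformly in $L$,
\begin{equation}\label{theta}
\theta_L(x)\geq\max\{0,\chi(x)-c/L\},\qquad
\theta_L(0)\leq\theta_L(x)+O(|x|).
\end{equation}

In Appendix~\ref{app-A} we show that, when $N$ divides $L+1$,
\begin{equation}\label{winding}
\int_{\mathbb{R}}\theta_L(x)\,\rmd x\leq\frac{2\pi}N=\int_{\mathbb{R}}\chi(x)\,\rmd x.
\end{equation}
By \eqref{theta}, the negative part of $\theta_L-\chi$ is at most
$\min\{|\chi|,c/L\}$, which tends to zero in $L^1$. So \eqref{winding} forces
$\theta_L\to\chi$ in $L^1$ along these values of $L$. The second inequality in
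\eqref{theta} then gives $\limsup\theta_L(0)\leq1+e_N$.

Finally, $\mathcal{Z}(0)=\sum_{j=1}^L(1+P_{j,j+1})$. Repeating its lowest
eigenvector periodically and averaging over translations, we obtain invariant
states with energy per site at most $e_N+o(1)$. This proves \eqref{eN}.

\subsection{The boost}

We prove Proposition~\ref{prop-boost}. For two tuples $\xi,\xi'$ of length $n$,
the rules \eqref{ident} give
\begin{equation}\label{move}
X[\xi']=\big(U(X\otimes1)U^{-1}\big)[\xi,\xi'],\qquad
U=U\big((\xi',\xi)\to(\xi,\xi')\big).
\end{equation}
The operator $U$ is a product of $n^2$ smooth unitary factors, and equals $1$ at
$\xi'=\xi$. Hence $X[\xi]$ is norm continuous in $\xi$. Taking $\xi'=\xi+t$, we
see that $\mathfrak{L}$ lies in the domain of $\delta$, with
\begin{equation}\label{graph}
\|\delta(X[\xi])\|\leq4n^2\|X\|.
\end{equation}
For $\xi=0$, the bond $(j,j+1)$ with $j\leq n$ carries $j$ of the crossings, and
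this gives \eqref{K}. Being dense and $\sigma$-invariant, $\mathfrak{L}$ is a
core.

It remains to approximate elements of $\mathfrak{L}$ by local operators in the
norm $\|X\|+\|\delta X\|$. Consider $X[\nu,x]$, and let $|x-y|\leq1/16$. Append
$M$ lines of rapidity $y$ and carry the line $x$ through them:
\begin{equation}
X[\nu,x]=X_M[\nu,y,\dots,y,x],\qquad X_{M+1}=\Rc(X_M\otimes1)\Rc^{-1},
\end{equation}
where $\Rc=\Rc(x-y)$ acts on the last two factors.

Write $X_M=Y_M\otimes1+X_M^\circ$, where $Y_M$ is the normalized trace of $X_M$
over its last factor. The operator $Y_M\otimes1\otimes1$ commutes with $\Rc$, and
$\|\Rc-1\|\leq1/8$. So $X_{M+1}$ differs from $X_M\otimes1$ by at most
$\frac14\|X_M^\circ\|$ in norm, and
$\|X_{M+1}^\circ\|\leq\frac12\|X_M^\circ\|$. By \eqref{graph},
$Y_M[\nu,y,\dots,y]$ converges to $X[\nu,x]$ in the required norm.

Any line can be placed last. Hence any line can be traded for finitely many lines
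of nearby rapidity, with arbitrarily small error. Finitely many such steps bring
all rapidities to zero, and the proof is complete.

\subsection{The KMS condition}

We use the following theorem \cite[Theorem 1.4]{PW}, see also
\cite[Theorem 5.3.22]{BR}. Let $\sigma$ be a strongly continuous group of
automorphisms of a unital $C^*$-algebra, and let $\delta_k$ be the generator of
$\sigma^{\otimes k}$. Suppose that a state $\omega$ satisfies
\begin{equation}\label{passive}
-\rmi\,\omega^{\otimes k}\big(v^*\delta_k(v)\big)\geq0
\end{equation}
for every $k$ and every unitary $v$ in the domain of $\delta_k$. Then $\omega$ is
$\sigma$-invariant and is a KMS state at some inverse temperature
$\beta\in[0,\infty]$. Here $\beta=0$ means a trace, and $\beta=\infty$ means that
the generator of $\sigma$ in the GNS representation is non-negative.

We verify \eqref{passive} for a ground state. First let $v$ act on the first $n$
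sites of $k$ copies of the half-chain. In Proposition~\ref{prop-strip} take
$L=2n(M+1)$, and insert $v$ after $2n,4n,\dots,2nM$ sites have been passed. At
$x=0$ every crossing operator equals $1$. Therefore
\begin{equation}
\cH(0)=\cH_0+\sum_{r=1}^Mv_r^*\cH_rv_r,
\end{equation}
where $v_r$ is the translate of $v$ by $2nr$, and $\cH_r$ collects the crossings
that follow the $r$th insertion and precede the next one.

The operator $\cH_r$ is a sum, over the copies, of terms
$w_j(P_{j,j+1}-e_N)$ with $j>2nr$, and $w_{2nr+j}=j$ for $1\leq j\leq n$. So
$v_r^*\cH_rv_r-\cH_r$ is a translate of $-\rmi v^*\delta_k(v)$. By \eqref{eN},
each $\cH_r$ has zero expectation. Proposition~\ref{prop-strip} now gives
\begin{equation}
-\rmi M\,\omega^{\otimes k}\big(v^*\delta_k(v)\big)\geq-c,
\end{equation}
and letting $M\to\infty$ proves \eqref{passive} for local $v$.

The domain of $\delta_k$ is a Banach $*$-algebra in the norm
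$\|X\|+\|\delta_kX\|$, and local operators are dense in it. If local operators
$X_j$ converge in this norm to a unitary $v$, so do the local unitaries
$X_j(X_j^*X_j)^{-1/2}$. Thus \eqref{passive} holds in general, and $\omega$ is a
KMS state for some $\beta$. In Appendix~\ref{app-B} we show that \eqref{eN}
forces $\beta=N$. This completes the proof of Theorem~\ref{Th2}.

\section{The free energy}

We now continue $F$ analytically in the rapidity of a group of lines. Moving a
single line gives the upper bound. Moving one of two equal groups up to the
limiting value $\rmi N$ gives the lower bound.

\subsection{Analytic continuation}

Let $\alpha$ and $\nu$ be real tuples, and label the tensor factors by lines.
Then $U((\alpha,\nu)\to(\nu,\alpha))$ becomes a product $\bR(\alpha,\nu)$ of
factors $R(\alpha_j-\nu_k)$, where $R(x)=(x-\rmi P)/(x-\rmi)$. By \eqref{ident},
\begin{equation}\label{product}
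X[\nu]\,Y[\alpha]=\big(X_\nu\bR\,Y_\alpha\bR^{-1}\big)[\nu,\alpha].
\end{equation}

Let $t$ denote transposition in the lines $\alpha$. For $0\leq\Im z\leq N$ define
a linear functional $\omega_z$ and a matrix $\bQ$ by
\begin{equation}
\omega_z(X_\nu Y_\alpha^t)=\omega\big(X[\nu]\,\sigma_z(Y[\alpha])\big),\qquad
\bQ=\big(\bR(\alpha+z,\nu)^t\big)^{-1}.
\end{equation}
The matrix $\bQ$ is a product of factors $Q(x)$, with $x=\alpha_j+z-\nu_k$ and
\begin{equation}\label{Q}
Q(x)=\big(R(x)^t\big)^{-1}=\frac{(x-\rmi)(x-\rmi N+\rmi P^t)}{x(x-\rmi N)},\qquad
Q(x)^t=S(x)R(\rmi N-x).
\end{equation}

Since $(X_\nu\bR Y_\alpha)^t=X_\nu Y^t_\alpha\bR^t$, we can invert
\eqref{product}. For every operator $B$ and all but finitely many real $z$,
\begin{equation}\label{invert}
\omega\big(B[\nu,\alpha+z]\big)=\omega_z\big((B\bR)^t\,\bQ\big),\qquad
\bR=\bR(\alpha+z,\nu).
\end{equation}
The operator $B=\Pi_\nu\Pi_\alpha$ satisfies $B\bR=B$, so
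\begin{equation}\label{Fz}
F(\alpha+z,\nu)=\omega_z(\Pi_\nu\Pi_\alpha\bQ).
\end{equation}

\begin{proposition}\label{prop-cont}
The function
\begin{equation}
\Phi(z)=\frac{F(\alpha+z,\nu)}{\prod_{j,k}\phi(\alpha_j+z-\nu_k)}
\end{equation}
extends to a bounded continuous function on $|\Im z|\leq N$, holomorphic inside,
with $\Phi(\bar z)=\overline{\Phi(z)}$. It is continuously differentiable up to
the line $\Im z=N$.
\end{proposition}

\begin{proof}
In the strip $0\leq\Im x\leq N$ the matrix $Q(x)/\phi(x)$ is bounded at infinity,
and holomorphic except for a pole at $x=0$. So \eqref{Fz} and Theorem~\ref{Th2}
extend $\Phi$ to the upper strip, with at most power-like growth at finitely many
real points. On the real axis $\Phi$ is real and locally bounded. It therefore
extends by reflection, and these singularities are removable. The last claim
holds because $Y[\alpha]$ is in the domain of $\delta$, so that
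$\partial_z\omega(X\sigma_z(Y))=\omega(X\sigma_z(\delta Y))$.
\end{proof}

\subsection{The upper bound}

We prove Proposition~\ref{prop-upper}. Let $\alpha$ be a single line of rapidity
zero.

The map $\gamma:X[\nu]\mapsto(1\otimes X)[0,\nu]$ extends to an endomorphism of
$\mathfrak{B}$. On local operators it is the lattice shift, so it preserves
$\omega$. For real $z$,
\begin{equation}
(\bR\,\Pi_\nu\bR^{-1})[\nu,z]=(1\otimes\Pi)[z,\nu]
=\sigma_z\gamma\sigma_{-z}(\Pi[\nu]),
\end{equation}
and this has expectation $F(\nu)$. Hence \eqref{invert} gives
\begin{equation}\label{shifted}
\omega_z\big(\bQ^{-1}\Pi_\nu\bQ\big)=F(\nu).
\end{equation}
By analytic continuation, \eqref{shifted} holds for $0<\Im z<N$.

Now let $z=s+\rmi N/2$. Let $\Omega$ be the GNS vector of the KMS state $\omega$
on $\mathfrak{B}$, and $J$ its modular conjugation. Tomita--Takesaki theory
\cite{BR} gives
\begin{equation}\omega_z(X_\nu Y_\alpha^t)=\big\langle\Omega,\,X[\nu]\cdot JY[s]^*J\,\Omega\big\rangle.
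\end{equation}
The maps $X\mapsto X[\nu]$ and $Y^t\mapsto JY[s]^*J$ are commuting
$*$-representations. So $\omega_z$ is a state, and $\omega_z(\Pi_\nu)=F(\nu)$.

For $\Im x=N/2$ the matrix $x-\rmi N+\rmi P^t$ is normal, with eigenvalues $x$
and $\bar x$. By \eqref{phiS} we also have $|\phi(x)|=|x-\rmi|/|x|$. Thus
$\bQ=q\,\mathbf{U}$, where $\mathbf{U}$ is unitary and
$|q|=\prod_k|\phi(z-\nu_k)|$. Write
\begin{equation}
\Pi_\nu\Pi_\alpha\mathbf{U}
=\Pi_\nu\cdot\Pi_\alpha\mathbf{U}\cdot\mathbf{U}^{-1}\Pi_\nu\mathbf{U}.
\end{equation}
The middle factor is a contraction. The outer factors are projectors, and both
have expectation $F(\nu)$, the second one by \eqref{shifted}. The Cauchy--Schwarz
inequality applied to \eqref{Fz} gives $|F(z,\nu)|\leq|q|F(\nu)$.

So $|\Phi|\leq F(\nu)$ on the line $\Im z=N/2$, and by reflection on
$\Im z=-N/2$. By the Phragm\'en--Lindel\"of principle the same bound holds on the
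real axis, where it is the statement $G(x,\nu)\leq G(\nu)$.

\subsection{The limiting case}

Let $\eta$ be as in Proposition~\ref{prop-lower}, and take $\alpha=\nu=\eta$. As
$F$ is symmetric, we may order $\eta$ so that it begins with a list of its
distinct values and also ends with such a list.

\begin{proposition}\label{prop-limit}
For real $s$,
\begin{equation}\label{endpoint}
\Phi(s+\rmi N)=\Theta(s)\prod_{j,k}\phi(\eta_j-\eta_k+s),
\end{equation}
where $|\Theta(s)|\leq1$, $\Theta(0)=1$, and $|\Theta'(0)|\leq cm/\varepsilon$
with an absolute constant $c$.
\end{proposition}

\begin{proof}
Transposition in $\alpha$ reverses the order of the crossings along each line of
$\alpha$. Inversion reverses it along all lines. So in $\bQ^t$ the order is
reversed along all lines, relative to $\bR(\alpha+z,\nu)$, and \eqref{Q} gives
\begin{equation}
\bQ^t=\prod_{j,k}S(\alpha_j+z-\nu_k)\cdot\bR(\nu+\rmi N,\alpha+z).
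\end{equation}
At $z=s+\rmi N$ the last factor is the unitary operator
\begin{equation}
W=W(s)=U\big((\eta,\eta+s)\to(\eta+s,\eta)\big).
\end{equation}
We return to labelling by positions, and define two contractions on
$V^{\otimes m}$:
\begin{equation}
W_1=(1\otimes\langle\one|)\,W\,(1\otimes|\one\rangle),\qquad
W_2=(\langle\one|\otimes1)\,W\,(|\one\rangle\otimes1).
\end{equation}

We have $(\Pi_\nu\Pi_\alpha\bQ)^t=\Pi_\nu\bQ^t\Pi_\alpha$, which equals
$\prod S\cdot\sum_{a,b}(W_1)_{ba}(E_{\one a})_\nu(E_{b\one})_\alpha$. Insert this
in \eqref{Fz}, and use \eqref{KMS} and \eqref{phiS}. We obtain \eqref{endpoint},
with
\begin{equation}
\Theta(s)=\sum_{a,b}(W_1)_{ba}\,\omega\big(E_{b\one}[\eta+s]\,E_{\one a}[\eta]\big).
\end{equation}
By \eqref{ident},
$E_{\one a}[\eta]=(W(E_{\one a}\otimes1)W^{-1})[\eta+s,\eta]$. Also
$(E_{b\one}\otimes1)W(E_{\one a}\otimes1)=E_{ba}\otimes W_2$. Therefore
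\begin{equation}
\Theta(s)=\omega\big(O(s)[\eta+s,\eta]\big),\qquad O(s)=(W_1\otimes W_2)\,W^{-1}.
\end{equation}
Since $\|O(s)\|\leq1$ and $O(0)=1$, the first two claims follow, and
$|\Theta'(0)|\leq\|O'(0)\|$.

For an operator $D$ on $V^{\otimes m}\otimes V^{\otimes m}$, define $D_1,D_2$ in
the same way as $W_1,W_2$, and put $\mathcal{J}(D)=D_1\otimes1+1\otimes D_2-D$.
Then $O'(0)=\mathcal{J}(W'(0))$ and $\|\mathcal{J}(D)\|\leq3\|D\|$. Moreover,
$\mathcal{J}(D)=0$ if $D$ acts on only one of the two halves and annihilates
$|\one\rangle\otimes|\one\rangle$.

Now $W'(0)$ is the sum over $j$ of the derivatives obtained by shifting only the
$j$th line of $\alpha$, from $\eta_j$ to $\eta_j+s$. The corresponding operator
takes the entry $\eta_j+s$ from position $m+j$ to position $j$, and leaves all
other values in place. As it depends only on the initial and final tuples, it
factors into three transpositions of $\eta_j+s$ with an entry equal to $\eta_j$:
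\begin{enumerate}
\item within the second half, to the first position at which $\eta_j$ occurs;
\item from there, to the last position of the first half at which $\eta_j$ occurs;
\item within the first half, to position $j$.
\end{enumerate}
Each factor equals $1$ at $s=0$ and fixes $|\one\rangle\otimes|\one\rangle$. So
$\mathcal{J}$ annihilates the derivatives of the first and third factors.

By our ordering of $\eta$, in the second factor the shifted line crosses at most
two lines of each rapidity. The derivative of this factor therefore has norm at
most $\sum_{l\in\mathbb{Z}}4/(1+l^2\varepsilon^2)=O(1/\varepsilon)$. Summing over
$j$ completes the proof.
\end{proof}

\subsection{The lower bound}

We prove Proposition~\ref{prop-lower}, and then Theorem~\ref{Th1}. Put
\begin{equation}
A(z)=\int_0^\infty\kappa(k)|\hat\eta(k)|^2\Big(1-\frac{\cos kz}{\cosh Nk}\Big)\rmd k.
\end{equation}
This function is holomorphic for $|\Im z|<N+1$ and bounded for $|\Im z|\leq N$.
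It is non-negative on the real axis, and $A(\rmi N)=0$. By \eqref{kappa},
\begin{equation}\label{ReA}
\Re A(s+\rmi N)=\sum_{j,k}\log\frac{\phi(\eta_j-\eta_k+s)}{\phi(\eta_j-\eta_k)}.
\end{equation}

Consider
\begin{equation}
h(z)=\frac{\Phi(z)\,e^{-A(z)}}{\prod_{j,k}\phi(\eta_j-\eta_k)}.
\end{equation}
By \eqref{endpoint} and \eqref{ReA}, $|h(s+\rmi N)|=|\Theta(s)|\leq1$ and
$h(\rmi N)=1$. For real $s$, Proposition~\ref{prop-upper} gives
\begin{equation}
0\leq h(s)\leq\phi(0)^{-m}\,G(\eta+s,\eta)\leq\phi(0)^{-m}\,G(\eta).
\end{equation}
By the three lines theorem,
\begin{equation}
|h(\rmi y)|\leq\big(\phi(0)^{-m}G(\eta)\big)^{1-y/N},\qquad0<y<N.
\end{equation}
The left-hand side tends to $1$ as $y\to N$, so $G(\eta)>0$. Taking logarithms,
dividing by $1-y/N$ and letting $y\to N$, we find
\begin{equation}\label{slope}
\log G(\eta)\geq m\log\phi(0)-N\,\partial_y\log|h(\rmi y)|\Big|_{y=N}.
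\end{equation}
The product in \eqref{endpoint} is even in $s$. Hence the derivative in
\eqref{slope} equals
\begin{equation}
\Re\big(\rmi\Theta'(0)\big)+\int_0^\infty\kappa(k)\,k\tanh(Nk)\,|\hat\eta(k)|^2\,\rmd k.
\end{equation}
With Proposition~\ref{prop-limit}, this proves \eqref{lower}.

We turn to Theorem~\ref{Th1}. For $n$ lines of rapidity zero,
$G(0,\dots,0)=F_nC_N^{n(n-1)}$. Proposition~\ref{prop-upper} thus gives
$F_{n+1}\leq C_N^{-2n}F_n$, and hence $F_n\leq C_N^{-n(n-1)}$.

For the lower bound, let $n$ be large and set
\begin{equation}
\varepsilon=\frac1{\log n},\qquad M=\lceil\sqrt n\,\log n\rceil,\qquad
r=\lceil n/M\rceil\geq2.
\end{equation}
Let $\eta$ contain the value $l\varepsilon$ with multiplicity $r(M-|l|)$, for
$|l|<M$. Its length is $m=rM^2=O(n^{3/2}\log n)$, and it contains at least $n$
zeros. So $G(0,\dots,0)\geq G(\eta)$, by Proposition~\ref{prop-upper} again.

For this choice,
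\begin{equation}
\hat\eta(k)=r\,\frac{\sin^2(M\varepsilon k/2)}{\sin^2(\varepsilon k/2)},\qquad
\kappa(k)\,k\tanh(Nk)\leq2e^{-k}\min\{1,N^2k^2\}.
\end{equation}
For $k\leq\pi/\varepsilon$ we have
$\hat\eta(k)\leq r\min\{M^2,\pi^2/(\varepsilon k)^2\}$. This range contributes
$O(r^2M/\varepsilon^3)$ to the integral in \eqref{lower}. The range
$k>\pi/\varepsilon$ contributes $O(m^2e^{-\pi/\varepsilon})=o(1)$. Both
$r^2M/\varepsilon^3$ and $m/\varepsilon$ are $O(n^{3/2}\log^2n)$. Therefore
\begin{equation}
\log\big(F_nC_N^{n(n-1)}\big)\geq-O\big(n^{3/2}\log^2n\big),
\end{equation}
and Theorem~\ref{Th1} is proved.

\appendix

\section{A polynomial trial vector}\label{app-A}

We prove \eqref{winding}. Let $L+1=Nm$, and take variables
$z=(z_1,\dots,z_{L+1})$. Let $s_j$ exchange $z_j$ and $z_{j+1}$. We construct a
polynomial $\Psi(z)\in V^{\otimes(L+1)}$, of degree at most $m-1$ in each
variable, such that
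\begin{equation}\label{exchange}
(s_j\Psi)(z)=\frac{1+\rmi xP_{j,j+1}}{1-\rmi x}\,\Psi(z),\qquad x=z_j-z_{j+1}.
\end{equation}

In components indexed by words $w$, this says that $\Psi_{s_jw}=\tau_j\Psi_w$,
where
\begin{equation}
\tau_j=-s_j+\rmi\,\frac{1-s_j}{z_j-z_{j+1}}.
\end{equation}
It is standard that the $\tau_j$ satisfy the Coxeter relations of the symmetric
group, see \cite{RTVZ}. They do not raise the maximal degree in a single
variable.

Let $w_0$ be the word consisting of $N$ consecutive blocks of length $m$, of
colours $1,\dots,N$. Put $\Psi_{w_0}=\prod(1-\rmi z_j+\rmi z_k)$, the product
being over pairs $j<k$ in the same block. If $j$ and $j+1$ lie in one block, then
$\Psi_{w_0}$ is $1-\rmi x$ times an $s_j$-symmetric polynomial, so
$\tau_j\Psi_{w_0}=\Psi_{w_0}$. The rule $\Psi_{s_jw}=\tau_j\Psi_w$ therefore
defines $\Psi_w$ consistently for all rearrangements $w$ of $w_0$. We set the
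remaining components to zero.

Let $f(x)=\Psi(x,0,\dots,0)$ and $g(x)=\Psi(0,\dots,0,x)$. These are polynomials
of degree at most $m-1$, and $f(0)\neq0$. By \eqref{exchange}, $g=Zf$. For real
$x$ with $f(x)\neq0$ it follows that
\begin{equation}\label{phase}
L\theta_L(x)\leq\frac{\langle f,\mathcal{Z}f\rangle}{\|f\|^2}
=\Im\frac{\langle g,g'\rangle}{\|g\|^2}-\Im\frac{\langle f,f'\rangle}{\|f\|^2}.
\end{equation}

A scalar polynomial $p$ satisfies
$\int_{\mathbb{R}}|\Im(p'/p)|\,\rmd x\leq\pi\deg p$. The quantity
$\langle f,f'\rangle/\|f\|^2$ is the average of $p'/p$ for $p=\langle v,f\rangle$,
over a standard complex Gaussian vector $v$. To see this, split $f'$ into parts
parallel and orthogonal to $f$. So each term on the right of \eqref{phase} has
$L^1$ norm at most $\pi(m-1)$. Since $m-1\leq L/N$, \eqref{winding} follows.

\section{The inverse temperature}\label{app-B}

Let $\omega$ be a KMS state for $\sigma$ at inverse temperature
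$\beta\in[0,\infty]$, with $\omega(P_{1,2})=e_N$. We show that $\beta=N$.

Summing over single colours $a,b$, define a finite positive measure $\mu$ by
\begin{equation}
\sum_{a,b}\omega\big(E_{ab}[0]\,E_{ba}[x]\big)=\int e^{\rmi\lambda x}\,\rmd\mu(\lambda).
\end{equation}
The KMS condition says that $\rmd\mu(-\lambda)=e^{-\beta\lambda}\rmd\mu(\lambda)$
for $\lambda>0$. By \eqref{product}, the left-hand side equals
\begin{equation}
\frac{(x-\rmi N)\big(x\,w(x)+\rmi\big)}{1+x^2},\qquad w(x)=\omega(P[0,x]).
\end{equation}
Here $w$ is real and continuous, and $w(0)=e_N$.

Put $p(\lambda)=\int_{[\lambda,\infty)}e^{-N(\lambda'-\lambda)}\rmd\mu(\lambda')$,
so that $\mu=Np-p'$ as distributions. Dividing by $x-\rmi N$, we get
\begin{equation}
\frac{x\,w(x)+\rmi}{1+x^2}=\rmi\int e^{\rmi\lambda x}p(\lambda)\,\rmd\lambda.
\end{equation}
The imaginary part of this identity, and the derivative of its real part at
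$x=0$, give
\begin{equation}\label{pq}
p(\lambda)+p(-\lambda)=e^{-|\lambda|}\quad\text{a.e.},\qquad
w(0)=-1+2\int_0^\infty\lambda\,q(\lambda)\,\rmd\lambda,
\end{equation}
where $q(\lambda)=p(-\lambda)$.

On $\lambda>0$ consider the measure
\begin{equation}
\rmd\zeta(\lambda)=e^{-N\lambda}\rmd\mu(\lambda)-\rmd\mu(-\lambda)
=\big(e^{-N\lambda}-e^{-\beta\lambda}\big)\rmd\mu(\lambda),
\end{equation}
which has constant sign. In terms of $q$,
\begin{equation}
\zeta=(N+1)e^{-(N+1)\lambda}-N(1+e^{-N\lambda})q-(1-e^{-N\lambda})q'.
\end{equation}
Multiplying by $e^{N\lambda}-1$ and integrating, we obtain almost everywhere
\begin{equation}\label{q}
4\sinh^2\Big(\frac{N\lambda}2\Big)q(\lambda)
=N-(N+1)e^{-\lambda}+e^{-(N+1)\lambda}
-\int_0^\lambda(e^{N\lambda'}-1)\,\rmd\zeta(\lambda').
\end{equation}

Use $\big(2\sinh\frac{N\lambda}2\big)^{-2}=\sum_{j\geq1}je^{-Nj\lambda}$. The first
three terms on the right of \eqref{q} contribute to $\int_0^\infty\lambda q$ the
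amount
\begin{equation}
\sum_{j\geq1}j\Big[\frac{N}{(Nj)^2}-\frac{N+1}{(Nj+1)^2}+\frac1{(Nj+N+1)^2}\Big]
=\sum_{j\geq1}\Big[\frac1{Nj}-\frac1{Nj+1}\Big]=\frac{1+e_N}2.
\end{equation}
Since $w(0)=e_N$, the last term in \eqref{q} must contribute zero. As $\zeta$ has
constant sign, $\zeta=0$.

If $\beta\neq N$, it follows that $\mu$ is concentrated at the origin. Then
$p(\lambda)+p(-\lambda)=Ne^{-N|\lambda|}$, which contradicts \eqref{pq} because
$N\geq2$. Hence $\beta=N$.

\begin{thebibliography}{99}

\bibitem{KIEU} V.~E. Korepin, A.~G. Izergin, F.~H.~L. Essler and D.~B. Uglov,
\emph{Correlation function of the spin-$\frac12$ XXX antiferromagnet},
Phys. Lett. A \textbf{190} (1994), 182--184.

\bibitem{KMST} N. Kitanine, J.~M. Maillet, N.~A. Slavnov and V. Terras,
\emph{Large distance asymptotic behaviour of the emptiness formation probability
of the XXZ spin-$\frac12$ Heisenberg chain}, J. Phys. A \textbf{35} (2002),
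L753--L758.

\bibitem{KLNS} V.~E. Korepin, S. Lukyanov, Y. Nishiyama and M. Shiroishi,
\emph{Asymptotic behavior of the emptiness formation probability in the critical
phase of XXZ spin chain}, Phys. Lett. A \textbf{312} (2003), 21--26.

\bibitem{CNS} N. Crawford, S. Ng and S. Starr, \emph{Emptiness formation
probability}, Comm. Math. Phys. \textbf{345} (2016), 881--922.

\bibitem{BHN} H. Boos, A. Hutsalyuk and Kh. Nirov, \emph{On the calculation of the
correlation functions of the $\mathfrak{sl}_3$-model by means of the reduced qKZ
equation}, J. Phys. A \textbf{51} (2018), 445202.

\bibitem{RK} G.~A.~P. Ribeiro and A. Kl\"umper, \emph{Correlation functions of the
integrable $SU(n)$ spin chain}, J. Stat. Mech. (2019), 013103.

\bibitem{CP} F. Colomo and A.~G. Pronko, \emph{Thermodynamics of the six-vertex
model in an L-shaped domain}, Comm. Math. Phys. \textbf{339} (2015), 699--728.

\bibitem{Su} B. Sutherland, \emph{Model for a multicomponent quantum system},
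Phys. Rev. B \textbf{12} (1975), 3795--3805.

\bibitem{BW} J.~J. Bisognano and E.~H. Wichmann, \emph{On the duality condition
for a Hermitian scalar field}, J. Math. Phys. \textbf{16} (1975), 985--1007.

\bibitem{Ba} R.~J. Baxter, \emph{Exactly Solved Models in Statistical Mechanics},
Academic Press, 1982.

\bibitem{PKL} I. Peschel, M. Kaulke and \"O. Legeza, \emph{Density-matrix spectra
for integrable models}, Ann. Phys. (Leipzig) \textbf{8} (1999), 153--164.

\bibitem{Te} M.~G. Tetel'man, \emph{Lorentz group for two-dimensional integrable
lattice systems}, Sov. Phys. JETP \textbf{55} (1982), 306--310.

\bibitem{Th} H.~B. Thacker, \emph{Corner transfer matrices and Lorentz invariance
on a lattice}, Physica D \textbf{18} (1986), 348--359.

\bibitem{JM} M. Jimbo and T. Miwa, \emph{Algebraic Analysis of Solvable Lattice
Models}, Amer. Math. Soc., 1995.

\bibitem{Ko} Y. Koyama, \emph{Staggered polarization of vertex models with
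$U_q(\widehat{sl}(n))$-symmetry}, Comm. Math. Phys. \textbf{164} (1994), 277--291.

\bibitem{BJMST} H. Boos, M. Jimbo, T. Miwa, F. Smirnov and Y. Takeyama,
\emph{Reduced qKZ equation and correlation functions of the XXZ model},
Comm. Math. Phys. \textbf{261} (2006), 245--276.

\bibitem{St} Yu.~G. Stroganov, \emph{A new calculation method for partition
functions in some lattice models}, Phys. Lett. A \textbf{74} (1979), 116--118.

\bibitem{DZ} P. Di Francesco and P. Zinn-Justin, \emph{The quantum
Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and
extended Joseph polynomials}, J. Phys. A \textbf{38} (2005), L815--L822.

\bibitem{RTVZ} R. Rim\'anyi, V. Tarasov, A. Varchenko and P. Zinn-Justin,
\emph{Extended Joseph polynomials, quantized conformal blocks, and a Selberg type
integral}, J. Geom. Phys. \textbf{62} (2012), 2188--2207.

\bibitem{PW} W. Pusz and S.~L. Woronowicz, \emph{Passive states and KMS states for
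general quantum systems}, Comm. Math. Phys. \textbf{58} (1978), 273--290.

\bibitem{GL} D. Guido and R. Longo, \emph{Natural energy bounds in quantum
thermodynamics}, Comm. Math. Phys. \textbf{218} (2001), 513--536.

\bibitem{BR} O. Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum
Statistical Mechanics}, vols.~1 and~2, 2nd ed., Springer, 1987 and 1997.

\end{thebibliography}

\end{document}
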